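\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{corollary*}{Corollary}
\newcommand{\bigO}{\mathrm{O}}
\newcommand{\E}{\mathbb{E}}

\title{\textbf{Deterministic Maximal Independent Set in\\
$\bigO((\lg\lg n)^2)$ Rounds of the Congested Clique}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds a maximal independent set of an
$n$-vertex graph in $\bigO((\lg\lg n)^2)$ rounds of the Congested Clique. For
general graphs, no deterministic algorithm with $o(\lg n)$ rounds was known.
The algorithm first compresses the graph, batch by batch, into a sparse
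\emph{skeleton}, in a way that resembles a scheme that Grigorescu, Ismaili Alaoui, Nakajima,
Shirazi Mofrad, and Wild (2026) use for Eulerian tours. It then shrinks a pool
of candidate vertices at doubly exponential speed, using the skeleton to compare
pools. The nodes share a table that depends only on $n$ and that they find by
exhaustive search. All other local computation takes polynomial time.
\end{abstract}

\section{Introduction}

We consider the problem of finding a \emph{maximal independent set} (MIS) of a
graph deterministically in the \emph{Congested Clique}, where $n$ nodes, one per
vertex, exchange short messages in synchronous rounds. With randomness,
$\bigO(\lg\lg n)$ rounds suffice~\cite{GGKMR18}. Without it, the best bound for
general graphs has been $\bigO(\lg n)$~\cite{CDP21a}. We remove most of this
gap.

\begin{theorem*}[Main]
There is a deterministic Congested Clique algorithm that computes a maximal
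independent set of every $n$-vertex graph in $\bigO((\lg\lg n)^2)$ rounds. Apart
from the construction of a polynomial-size table that depends only on $n$, each
node runs in polynomial time.
\end{theorem*}

MIS is the basic symmetry-breaking problem of parallel and distributed
computing, and it has been a test case for derandomization since the algorithms
of Luby~\cite{Luby86} and of Alon, Babai, and Itai~\cite{ABI86}. Giliberti and
Parsaeian~\cite{GP24} name a deterministic MIS algorithm with sublogarithmic
round complexity as a key challenge for massively parallel computation (MPC)
with linear memory, a close relative of the Congested Clique. The theorem
answers this question in the Congested Clique. Section~\ref{s:conclusion} says
what carries over to MPC.

\paragraph{Previous Work.}
Luby's algorithm removes a constant fraction of the edges in each step, in
expectation. Censor-Hillel, Parter, and Schwartzman~\cite{CPS17} brought the
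method of conditional expectations to the Congested Clique and obtained
$\bigO(\lg\Delta\lg n)$ rounds, where $\Delta$ is the maximum degree. Czumaj,
Davies, and Parter~\cite{CDP21a} improved this to $\bigO(\lg\Delta)$. For graphs
of arboricity $\lambda$, the MPC algorithm of Fischer, Giliberti, and
Grunau~\cite{FGG23} gives $\bigO(\lg\lambda+\lg\lg n)$ rounds. On graphs with
$n^{1+\Omega(1)}$ edges, all of these bounds are at least logarithmic. The
weaker $2$-ruling set problem can be solved deterministically in $\bigO(1)$
rounds~\cite{GP24}.

The randomized algorithm of Ghaffari, Gouleakis, Konrad, Mitrovi\'c, and
Rubinfeld~\cite{GGKMR18} runs the greedy algorithm on a random sample of the
vertices, which leaves a much sparser graph (see also~\cite{ACGMW15}). Faster
randomized algorithms are known for restricted graph classes~\cite{CEFH25}.
A union bound over all inputs, as in Adleman's theorem~\cite{Adleman78}, can
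replace randomness by a fixed list of random strings. Non-explicit objects of
this kind have been used in MPC, with polynomially more machines~\cite{CDP21b}.
The Congested Clique has no such reserve, since a dense input already fills the
network.

A related sequential algorithm is that of Grigorescu, Ismaili Alaoui, Nakajima,
Shirazi Mofrad, and Wild~\cite{GINSW26}, which writes out an Eulerian tour using
$\bigO(n)$ words of memory. It rests on two devices. A sparse \emph{skeleton} is
computed first and steers the rest of the computation. The edges are handled in
\emph{batches} that just fit in memory, and of each batch only a forest with
the same degree parities is kept.

\paragraph{Our Results.}
Used in parallel, with forests as the sparse remainder, these two devices
directly give Eulerian tours in $\bigO(\lg\lg n)$ rounds
(Section~\ref{s:prelim}), improving the $\bigO(\lg n\lg^*n)$ rounds that Forster
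and de Vos~\cite{FV23} need for an Eulerian orientation. For MIS we keep a cut
sparsifier of each batch instead. The resulting skeleton predicts, for all
independent sets at once, how many edges they leave behind.

The main new ingredient is the Selector Lemma of Section~\ref{s:fast}. It gives
a short, fixed list of ways to thin out a pool of vertices such that, for every
graph, some thinned pool is almost as good to sample from as the whole pool.
The list is short enough to try out, and the skeleton makes each trial cheaper
as the pool shrinks. Table~\ref{t:results} compares the bounds.

\begin{table}
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}lll@{}}
\toprule
\textbf{Algorithm} & \textbf{Setting} & \textbf{Rounds}\\
\midrule
Luby~\cite{Luby86}; Alon et al.~\cite{ABI86} & Randomized & $\bigO(\lg n)$\\
Ghaffari et al.~\cite{GGKMR18} & Randomized & $\bigO(\lg\lg\Delta)$\\
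\midrule
Censor-Hillel et al.~\cite{CPS17} & Deterministic & $\bigO(\lg\Delta\lg n)$\\
Czumaj et al.~\cite{CDP21a} & Deterministic & $\bigO(\lg\Delta)$\\
Fischer et al.~\cite{FGG23} & Deterministic, arboricity $\lambda$ &
  $\bigO(\lg\lambda+\lg\lg n)$\\
\midrule
\textbf{This paper} & Deterministic & $\bigO((\lg\lg n)^2)$\\
\bottomrule
\end{tabular}
\caption{MIS algorithms for the Congested Clique. Ours relies on the model's
free local computation to construct its table.}
\label{t:results}
\end{table}

\section{Preliminaries}
\label{s:prelim}

\paragraph{Definitions.}
Graphs are simple and undirected, and $\lg$ is the binary logarithm. A vertex
\emph{survives} an independent set $I$ if it is neither in $I$ nor adjacent to
$I$. An edge survives if both of its ends do. The union of $I$ and an MIS of the
surviving graph is an MIS of the whole graph. The \emph{greedy set} of a graph
under an order of its vertices is obtained by scanning the vertices in that
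order and taking each one that has no neighbour taken already.

\paragraph{Computational Model.}
The Congested Clique~\cite{LPPP05} has nodes $1,\ldots,n$, and node $v$
initially knows the edges at vertex $v$. In a round, every node may send a
different word of $\bigO(\lg n)$ bits to every other node. Local computation is
free. We assume that $n$ exceeds a suitable absolute constant. We also assume
that $n$ is a power of two, by adding isolated vertices and letting each node
simulate at most two.

\paragraph{Lists of Records.}
A \emph{record} consists of $\bigO(1)$ words. We store lists of $\bigO(n^2)$
records with $\bigO(n)$ records per node. Lenzen~\cite{Lenzen13} showed that
such a list can be sorted deterministically in $\bigO(1)$ rounds, and that any
messages can be delivered in $\bigO(1)$ rounds if each node sends and receives
$\bigO(n)$ words. Standard consequences are $\bigO(1)$-round procedures for
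prefix sums, sums and minima by key, lookups by key, duplicate removal, and
broadcasting $\bigO(n)$ records. We can also move the records of each key to a
single node, provided that each key has $\bigO(n)$ records.

We will also \emph{expand} lists. Suppose a rule known to all nodes turns each
record into a sequence of new records, $\bigO(n^2)$ in total. Drop the records
whose sequence is empty, compute prefix sums of the lengths, and cut the output
into $n$ slices of nearly equal size. Send each record to the nodes whose slices
meet its sequence. Every node sends and receives $\bigO(n)$ records and can then
generate its slice, so expansion takes $\bigO(1)$ rounds.

\paragraph{Known Tools.}
We use the following published results.
\begin{enumerate}
\item[(T1)] \emph{Luby step}~\cite{CDP21a} (see also~\cite{FGG23}). For an
absolute constant $\gamma>0$, one can find deterministically in $\bigO(1)$
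rounds an independent set that at most a $1-\gamma$ fraction of the edges
survive.
\item[(T2)] \emph{Sparsifiers}~\cite{BSS12}. Given $0<\varepsilon<1$ and a graph
on $\nu$ vertices with positive edge weights, one can find in deterministic
polynomial time a reweighted subgraph with $\bigO(\nu/\varepsilon^2)$ edges that
preserves the weight of every cut up to a factor $1\pm\varepsilon$.
\item[(T3)] \emph{Stability of greedy sets}~\cite{CHK16}. Fix a graph and a
vertex $v$, and order the vertices uniformly at random. The greedy sets of the
graph with and without $v$ have a symmetric difference of expected size at
most~$2$.
\item[(T4)] \emph{Concentration}~\cite{McDiarmid89}. If $X$ is a function of $r$
independent random variables, and changing one of them changes $X$ by at most
$b$, then $\Pr[|X-\E X|>\delta]\le2\exp(-2\delta^2/(rb^2))$.
\end{enumerate}
We also use the Chernoff bound: for $0<\delta\le1$, a binomial variable with
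mean at most $\mu$ exceeds $(1+\delta)\mu$ with probability at most
$\exp(-\delta^2\mu/3)$. An event has \emph{overwhelming probability} if it fails
with probability $n^{-\omega(1)}$.

\paragraph{Batching Lemma.}
In~\cite{GINSW26} the batches are processed one after another. To process them
simultaneously, we make each batch span few vertices, so that the remainders
are small even when taken together. For spanning forests, this way of forming
batches goes back to~\cite{KSV10,Korhonen16}.

\begin{lemma*}[Batching]
Let $\rho\ge1$, and suppose a rule replaces any set of edges spanning $\nu$
vertices by at most $\rho\nu$ of them, possibly with new one-word weights. A
\emph{batching step} partitions the edges into batches and applies the rule to
each batch at a single node. On a graph with $N\le4n$ vertices, batching steps
of $\bigO(1)$ rounds each can be chosen so that at most
$256\rho^2N^{1+2^{-j}}$ edges remain after $j$ steps.
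\end{lemma*}
\begin{proof}
Let $M$ be the current number of edges. If $M\le N$, there is nothing to do.
Otherwise split the vertices into $r=\lceil\sqrt{M/N}\,\rceil$ groups of size at
most $2N/r$. Sort the edges by the pair of groups containing their ends, and cut
the edges of each pair into as few batches of at most $N$ edges as possible.
There are at most $M/N+r^2\le2r^2$ batches, and each spans at most $4N/r$
vertices. So at most $8\rho rN\le16\rho\sqrt{MN}$ edges remain. Thus a step
reduces $M/(256\rho^2N)$ to at most its square root, and this ratio is
initially at most $N$.
\end{proof}

As a first application, we parallelize the algorithm of~\cite{GINSW26}.

\begin{corollary*}
An Eulerian tour of a connected graph with even degrees, given by the direction
and position of each edge, can be computed deterministically in
$\bigO(\lg\lg n)$ rounds.
\end{corollary*}
\begin{proof}
Keep a spanning forest of each batch. After $\bigO(\lg\lg n)$ steps,
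$\bigO(n)$ edges remain, and one node finds a spanning tree among them. Now
start again on the non-tree edges, using the Forest Lemma of~\cite{GINSW26}:
every graph contains a forest whose removal leaves all degrees even. A node
keeps this forest of its batch and splits the rest into circuits. The
$\bigO(n)$ edges left at the end form, together with the tree, a connected
spanning subgraph with even degrees. One node broadcasts an Eulerian tour of it.
Each circuit is to be inserted at the first visit to its start vertex, so
sorting the edges by (position in this tour, circuit, position in the circuit)
gives the result.
\end{proof}

\section{Algorithm}

Most of this section proves the following statement about graphs of bounded
degree. The Main Theorem is derived from it at the end.

\begin{proposition*}
Let $N,\Delta,q,K$ be powers of two with
\begin{equation}\label{eq:params}
\lg n\le q\le K,\qquad q^{10}\le\Delta\le N\le4n,\qquad N\Delta K^{30}\le n^2,
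\end{equation}
and put $\tau=1+\lg(\lg n/\lg K)$. Let $\Gamma$ be a graph with $N$ vertices and
degrees at most $\Delta$, given as a list of records, and let $U$ be a vertex
set that meets every edge. In $\bigO(\tau)$ rounds we can deterministically find
an independent set $I\subseteq U$ that at most $N\Delta/\sqrt q$ edges survive.
\end{proposition*}

Here $q$ sets the accuracy and $K$ measures the spare capacity of the network.
Since $q\ge\lg n$ and $n$ is large, a record has $\bigO(q)$ bits, a factor $q$
absorbs any constant, and $\tau=\bigO(\lg\lg n)=o(\sqrt q)$. We use these facts
without comment.

\subsection{Overview}

The algorithm has two phases. The setup phase builds the skeleton. The main
phase narrows down the vertices from which $I$ will be taken.

\paragraph{Setup Phase.}
Put $h=NK^6$. The \emph{skeleton} $H$ is a list of at most $h$ edges of
$\Gamma$, with repetitions allowed. For a vertex set $A$, let $e_\Gamma(A)$ and
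$e_H(A)$ count the edges of $\Gamma$ and the entries of $H$ inside $A$.

\begin{lemma*}[Skeleton]
In $\bigO(\tau)$ rounds we can compute a skeleton $H$ in which every vertex
occurs at most $2K^6$ times and such that, for some $\eta=\bigO(\tau/q)$ and all
vertex sets $A$,
\begin{equation}\label{eq:skeleton}
\left|\frac{e_H(A)}{h}-\frac{e_\Gamma(A)}{N\Delta}\right|\le\eta .
\end{equation}
\end{lemma*}
\begin{proof}
Start with unit weights and apply the Batching Lemma with the following rule:
use (T2) with $\varepsilon=1/q$, and round the weights down to multiples of
$n^{-2}$. Here $\rho=\bigO(q^2)$, so after $\bigO(\tau)$ steps there remain
$\bigO(q^4N\sqrt K)\le NK^5$ edges. A weighted degree is the weight of a cut, so
it grows by a factor of at most $1+1/q$ per step and always stays below
$2\Delta$.

Twice the weight inside $A$ equals the sum of the weighted degrees in $A$ minus
the weight of the cut around $A$. Both terms are at most $2N\Delta$, and
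sparsifying all batches changes each by a factor $1\pm1/q$. Rounding removes
total weight at most $1$. So a step changes the weight inside $A$ by at most
$3N\Delta/q$.

Finally, list each edge of weight $x$ exactly $\lfloor xK^6/\Delta\rfloor$
times. Every vertex then occurs at most $2K^6$ times, so the list has at most
$h$ entries. An entry stands for weight $\Delta/K^6=N\Delta/h$, and the floors
lose total weight at most $NK^5\cdot\Delta/K^6\le N\Delta/q$.
\end{proof}

\paragraph{Main Phase.}
Put $w=Nq/\Delta$ and $\ell_0=\Delta/q$. Then $w\ell_0=N$, $\ell_0\le n$, and
$q\le w\le4n/q^9$. We call the numbers $1,\ldots,h$ \emph{tests}. Pools of
vertices are represented as follows. A \emph{board} of length $\ell$, where
$\ell\le\ell_0$ is a power of two, consists of
\begin{itemize}
\item an array of \emph{cells} with $w$ rows and $\ell$ columns;
\item a number $h'\le h$; the tests $1,\ldots,h'$ are called \emph{real};
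\item a set of \emph{conflicts}, which are pairs of cells in different rows,
with each cell in at most $\Delta$ conflicts;
\item for each cell, a set of at most $4\Delta K^6=(4q/w)h$ tests that it
\emph{hits}.
\end{itemize}
We store a board as one record for each conflict and each hit, so at most
$5w\ell\Delta K^6$ records. All nodes know $h'$.

A \emph{transversal} $T$ consists of one cell from each row. Given an order of
the rows, its greedy set is the greedy set of the graph of conflicts within $T$.
A set of cells \emph{misses} a test if the test is real and none of the cells
hits it. Let $x_t(T)$ be the probability that the greedy set of $T$ misses test
$t$ when the rows are ordered uniformly at random, and let
$\varphi(T)=\frac1h\sum_tx_t(T)$. For a uniformly random transversal $T$ of a
board $B$, define
\[
f(B)=\E\,\varphi(T),\qquad
c(B)=\E[\text{number of conflicts within }T],\qquad
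\Phi(B)=f(B)+\frac{c(B)}{wq^2}.
\]
Note that $B$ has exactly $\ell^2c(B)$ conflicts. If the \emph{potential}
$\Phi(B)$ is small, then a random transversal is sparse and its greedy set
misses few tests.

The first board $B_0$ has length $\ell_0$, and its cells are the $N$ vertices of
$\Gamma$. Its conflicts are the edges that join vertices of $U$ in different
rows. Its real tests are the entries of $H$. A vertex $v\in U$ hits an entry if
one of the entry's ends is $v$ or a neighbour of $v$. This gives at most
$(\Delta+1)2K^6\le4\Delta K^6$ hits per cell. Vertices outside $U$ have no
conflicts and no hits. To build $B_0$ in $\bigO(1)$ rounds, number the entries
of $H$ at each vertex, expand every vertex and every edge end into $2K^6$
lookups, and remove duplicates.

If $J$ is a greedy set of a transversal of $B_0$, then $J\cap U$ is independent
in $\Gamma$, and the tests missed by $J$ are exactly the entries of $H$ that
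survive $J\cap U$. The next lemma adapts the usual analysis of the greedy
algorithm on a sample~\cite{ACGMW15,GGKMR18}.

\begin{lemma*}[Start]
$\Phi(B_0)\le\eta+2/q$.
\end{lemma*}
\begin{proof}
Fix an order of the rows. Reveal a random transversal in this order, and let
$I$ be the part in $U$ of the greedy set built so far. Fix a vertex $u$. Just
before row $i$ is revealed, let $Y_i$ be the number of surviving neighbours of
$u$ that lie in $U$ and in row $i$; put $Y_i=0$ if $u$ no longer survives. Given
the past, one of these $Y_i$ neighbours is picked with probability $Y_i/\ell_0$.
It then joins $I$, and $u$ stops surviving. This happens at most once, so
$\sum_i\E Y_i\le\ell_0$.

If $u$ survives to the end, it has at most $\sum_iY_i$ surviving neighbours in
$U$. Since $U$ meets every edge, the expected number of surviving edges is at
most $N\ell_0=N\Delta/q$. By~\eqref{eq:skeleton}, $f(B_0)\le\eta+1/q$. Moreover,
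$c(B_0)\le N\Delta/\ell_0^2=wq$.
\end{proof}

We will construct boards $B_1,B_2,\ldots$, each obtained from its predecessor in
$\bigO(1)$ rounds by deleting cells, and maintain the invariant
\begin{equation}\label{eq:invariant}
\Phi(B_j)\le\eta+\frac{15j+2}{q}.
\end{equation}
After $\bigO(\tau)$ steps the length will be $1$. The right-hand side therefore
stays $\bigO(\tau/q)\le1/2$, and the last board is a single good transversal.

\paragraph{The Table.}
The Order, Probe, and Selector Lemmas below each assert that a random list has,
with overwhelming probability, a property that does not refer to the input. Each
list has polynomial size and depends only on $n$ and a constant number of powers
of two that are at most $4n$. The \emph{table} contains one valid list of each
kind for each of the polylogarithmically many choices of these parameters. The
properties are finite conditions, so every node can find the lexicographically
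first valid table by exhaustive search, without communication. The algorithm
makes no random choices.

\subsection{Naive Implementation}

The obvious plan is the method of conditional expectations: form several shorter
boards, evaluate their potentials, and keep the best. We first show how to
evaluate a potential. This rests on the fact that no single cell has much
influence on $\varphi$.

\begin{lemma*}[Smoothness]
Let $T_1,\ldots,T_r$ be random transversals of a board whose $rw$ cells are
chosen independently, not necessarily uniformly. Then
$\frac1r\sum_i\varphi(T_i)$ differs from its expectation by more than $1/q$ with
probability at most $2\exp(-rw/q^5)$.
\end{lemma*}
\begin{proof}
Suppose $T$ and $T'$ differ in one row. Compare both with the set obtained by
deleting that row. By (T3), their greedy sets under a common random order differ
in at most $4$ cells in expectation. A cell hits at most a $4q/w$ fraction of
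the tests, so $|\varphi(T)-\varphi(T')|\le16q/w$. Now (T4), with $rw$ variables
and $b=16q/(rw)$, gives the bound $2\exp(-rw/(128q^4))$.
\end{proof}

Next we replace the random order, transversal, and test by fixed lists.

\begin{lemma*}[Order]
With overwhelming probability, a list of $P=wq^8$ independent random orders of
the rows has the following property. For every graph on the rows with at most
$3wq^3$ edges and every set $X$ of rows, the fraction of listed orders whose
greedy set avoids $X$ is within $1/q$ of the fraction of all orders whose greedy
set avoids $X$.
\end{lemma*}
\begin{proof}
There are at most $\exp(wq^5)$ pairs of a graph and a set. By (T4), each fails
with probability at most $2\exp(-2wq^6)$.
\end{proof}

A \emph{probe} for length $\ell$ consists of a transversal $T$ of the
$w\times\ell$ array and $w$ \emph{slots}, each containing a test. Its
\emph{value} on a board is the average of $x_t(T)$ over the tests $t$ in its
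slots.

\begin{lemma*}[Probe]
With overwhelming probability, a list of $Q=\ell\Delta K^{14}$ independent
uniformly random probes has the following properties.
\begin{enumerate}
\item[(a)] On every board $B$ of length $\ell$, the average value of the probes
is within $2/q$ of $f(B)$.
\item[(b)] Any two cells in different rows lie together in at most $2Q/\ell^2$
probes.
\item[(c)] For any cell and test, at most $4Qw/(\ell h)$ slots contain the test
and belong to a probe containing the cell.
\end{enumerate}
\end{lemma*}
\begin{proof}
Fix a board $B$. By the Smoothness Lemma, the average of $\varphi$ over the $Q$
transversals is within $1/q$ of $f(B)$, except with probability
$2\exp(-Qw/q^5)$. Given the transversals, (T4) applied to the $Qw$ slots shows
that the average value is within $1/q$ of that average, except with probability
$2\exp(-2Qw/q^2)$. The total failure probability is at most
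$4\exp(-w\ell\Delta K^9)$. A board is described by $\bigO(w\ell\Delta K^7)$
bits, so a union bound proves (a).

The count in (b) is binomial with mean $Q/\ell^2\ge K^{14}$. The number of
probes containing a given cell is binomial with mean $Q/\ell\ge K^{14}$. Once
the transversals are fixed and this number is at most $2Q/\ell$, the count in
(c) is binomial with mean at most $2Qw/(\ell h)=2qK^8$. The Chernoff bound with
$\delta=1$ and a union bound over polynomially many cases prove (b) and (c).
\end{proof}

\begin{lemma*}[Evaluation]
Suppose we are given $D$ boards of length $\ell$, each with $c(B)\le wq^2$, and
that $Dw\ell\Delta K^{17}\le n^2$. In $\bigO(1)$ rounds we can compute the
potential of each board up to an error of $4/q$.
\end{lemma*}
\begin{proof}
We get $c(B)$ exactly by counting conflicts. To estimate $f(B)$, expand each
conflict into one record for every probe containing both of its cells. Expand
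each hit into one record for every slot counted in~(c). By (b) and (c), one
board yields at most
\[
\ell^2c(B)\cdot\frac{2Q}{\ell^2}
+w\ell\cdot\frac{4qh}{w}\cdot\frac{4Qw}{\ell h}
\le2Qwq^2+16Qwq\le3Qwq^2
\]
records. Add a header record for each probe. Over all boards there are at most
$4DQwq^2\le Dw\ell\Delta K^{17}\le n^2$ records, so the expansion is possible.

On each board, at most a $1/q$ fraction of the probes have more than $3wq^3$
conflict and hit records. Give these probes the value $0$. Each other probe fits
on one node, since $3wq^3\le n$. That node knows the conflicts within the
transversal and, for each slot, the set $X$ of rows that hit its test. By the
Order Lemma it can compute the probe's value up to $1/q$. Finally, average the
results for each board. Together with (a), the total error is at most $4/q$.
\end{proof}

This is where the skeleton pays off. With all edges of $\Gamma$ as tests, a cell
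could hit about $\Delta^2$ of them, and already $B_0$ could be too large for the
network. With the skeleton, evaluating a board costs only $\Delta K^{17}$
records per cell, so we can evaluate more boards at once as they get shorter.

It remains to decide which shorter boards to compare. Fixing the rows one at a
time takes at least $w$ steps and accumulates too much error. Thinning all rows
at once can be done in exponentially many ways.

\subsection{Fast Implementation}
\label{s:fast}

We show that a short list of ways to thin all rows suffices. This completes the
proof of the Proposition, after which we turn to arbitrary degrees.

\paragraph{Selectors.}
Let $k\le\ell$ be a power of two, and cut each row of the $w\times\ell$ array
into \emph{blocks} of $k$ consecutive cells. A \emph{selector} $\sigma$ picks one
cell from every block. Deleting all other cells from a board $B$, with their
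conflicts and hits, gives a board $B^\sigma$ of length $\ell/k$.

A union bound over all boards would call for far too many selectors. Instead we
write $f$ as an average over small pieces of the board and take the union bound
over short descriptions of these pieces. The argument is in the spirit of the
double sampling of Vapnik and Chervonenkis~\cite{VC71}.

\begin{lemma*}[Selector]
With overwhelming probability, a list $\sigma_1,\ldots,\sigma_D$ of
$D=k^2q^{12}$ independent uniformly random selectors has the following property.
Every board $B$ of length $\ell$ with $c(B)\le wq^2$ satisfies
\[
\frac1D\sum_{i=1}^D\Phi(B^{\sigma_i})\le\Phi(B)+\frac7q .
\]
\end{lemma*}
\begin{proof}
\emph{Conflicts.} The number of selectors that keep two given cells in different
rows is binomial with mean $D/k^2=q^{12}$. By the Chernoff bound, with
overwhelming probability it is at most $(1+1/q)D/k^2$ for all such pairs. Then
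the average of $c(B^{\sigma_i})$ is at most $(1+1/q)c(B)$, which adds at most
$1/q$ to the potential. It remains to show that $f$ grows by at most $6/q$ on
average.

\emph{Windows.} A \emph{window} $W$ consists of one block from each row. We
identify the transversals inside $W$ with $\{1,\ldots,k\}^w$, write
$\varphi_{B,W}$ for the restriction of $\varphi$ to them, and write
$\overline\varphi_{B,W}$ for its mean. A selector $\sigma$ picks one transversal
$\sigma(W)$ inside $W$. For a uniformly random window,
\begin{equation}\label{eq:windows}
f(B)=\E_W\,\overline\varphi_{B,W},\qquad
f(B^\sigma)=\E_W\,\varphi_{B,W}(\sigma(W)).
\end{equation}
Call $W$ \emph{light} in $B$ if it contains at most $wk^2q^3$ conflicts. A random
window contains $k^2c(B)\le wk^2q^2$ conflicts in expectation, so it is light
with probability at least $1-1/q$.

\emph{Sketches.} Let $W$ be light in $B$, and draw $z=wq^3$ independent uniform
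tests. For a fixed transversal $T$, (T4) shows that the average of $x_t(T)$ over
these tests is within $1/q$ of $\varphi(T)$, except with probability
$2\exp(-2wq)$. There are $k^w\le2^{wq}$ transversals inside $W$, so with
probability greater than $1/2$ this holds for all of them. The expected number
of hits between the cells of $W$ and the $z$ drawn tests is at most
$wk\cdot z\cdot4q/w=4wkq^4$. So with probability at least $1/2$ there are at
most $8wkq^4$ such hits. Fix a draw with both properties.

The \emph{sketch} of $(B,W)$ lists the positions of the $w$ blocks, the conflicts
inside $W$, which of the $z$ drawn tests are real, and the hits between $W$ and
the drawn tests. It has $\bigO(wk^2q^4)$ records of $\bigO(q)$ bits. Hence, over
all boards and all their light windows, there are at most $\exp(wk^2q^6)$
different sketches. A sketch determines $x_t(T)$ for each drawn test $t$ and each
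$T$ inside $W$, so it determines $\varphi_{B,W}$ up to $1/q$ at every point.

\emph{Union bound.} For each sketch that occurs, fix one pair $(B',W)$ having it,
before the selectors are drawn. The transversals
$\sigma_1(W),\ldots,\sigma_D(W)$ are independent and uniform inside $W$. By the
Smoothness Lemma,
\[
\frac1D\sum_i\varphi_{B',W}(\sigma_i(W))\le\overline\varphi_{B',W}+\frac1q
\]
fails with probability at most $2\exp(-wk^2q^7)$. So with overwhelming
probability it holds for all the fixed pairs. Assume that it does.

Now let $W$ be light in an arbitrary board $B$, and let $(B',W)$ be the fixed
pair with the same sketch. The functions $\varphi_{B,W}$ and $\varphi_{B',W}$
differ by at most $2/q$ everywhere, so
\[
\frac1D\sum_i\varphi_{B,W}(\sigma_i(W))\le\overline\varphi_{B,W}+\frac5q .
\]
Average this over $W$ using~\eqref{eq:windows}. Since $0\le\varphi\le1$, the
windows that are not light contribute at most a further $1/q$.
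\end{proof}

\paragraph{Bounded Degrees.}
We can now assemble the main phase. Each step spends the capacity freed by the
earlier steps, a device familiar from~\cite{ASSWZ18}.

\begin{proof}[Proof of the Proposition]
Compute $H$ and $B_0$. The Start Lemma gives~\eqref{eq:invariant} for $j=0$.
Suppose $B_j$ has length $\ell>1$. Put $s=\ell_0/\ell$ and $k=\min(\ell,sK)$.
The next board will have length $\ell/k$. Thus every step but the last replaces
$s$ by $s^2K$, and $s=K^{2^j-1}$ before the last step is taken. As $s\le n$,
there are $\bigO(\tau)$ steps. In particular, \eqref{eq:invariant} gives
$\Phi(B_j)\le1/2$, so $c(B_j)\le wq^2$.

Take the $D=k^2q^{12}$ selectors from the table. Since $kw\ell\le KN$, we have
by~\eqref{eq:params}
\[
D\,w\,\frac{\ell}{k}\,\Delta K^{17}\le kw\ell\,\Delta K^{29}
\le N\Delta K^{30}\le n^2 .
\]
We can therefore generate all the boards $B_j^{\sigma_i}$ by expansion, discard
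those with $c>wq^2$, and apply the Evaluation Lemma to the others. Let $B_{j+1}$
be one with the smallest estimated potential. By the Selector Lemma, some
generated board has potential at most $\Phi(B_j)+7/q\le1$, and this board is not
discarded. Hence $\Phi(B_{j+1})\le\Phi(B_j)+7/q+2\cdot4/q$, which
maintains~\eqref{eq:invariant}. The step takes $\bigO(1)$ rounds.

The last board is a transversal $T$ of $B_0$ with $\varphi(T)=\bigO(\tau/q)$ and
at most $wq^2\le n$ conflicts. Broadcast the conflicts, so that every node knows
the greedy sets of $T$ under the $P\le n$ listed orders. Assign each real test,
together with its at most $w$ hits, to one node. For each $i\le P$, every node
tells node $i$ how many of its tests the $i$th greedy set misses. Let $J$ be a
greedy set that misses the fewest. By the Order Lemma, applied to each test, $J$
misses at most $(\varphi(T)+1/q)h$ tests. Output $I=J\cap U$.
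By~\eqref{eq:skeleton}, the number of surviving edges is
$\bigO(\tau/q)N\Delta\le N\Delta/\sqrt q$.
\end{proof}

\paragraph{Arbitrary Degrees.}
The full algorithm works in \emph{stages}. Whenever it finds an independent set,
it adds the set to the output and deletes the vertices that do not survive. Let
$m$ be the number of edges at the start of a stage. If $m\le n$, one node
collects the remaining graph and completes the MIS. Otherwise let $d$ be the
least power of two with $m\le dn$, and put $g=n/d$. Define $\Delta_0=d$ and
\[
R_i=\text{the largest power of two with }R_i^{128}\le\min(\Delta_{i-1},g),
\qquad \Delta_i=R_i\Delta_{i-1}.
\]
If $R_1<\lg n$, the stage consists of one Luby step (T1).

Otherwise, continue the sequence up to the first $i$ with $\Delta_i\ge n$. The
\emph{class} of a vertex is the least $i\ge1$ such that its degree at the start
of the stage is at most $\Delta_i$. The class of an edge is the smaller of the
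classes of its ends. We process the classes one after another.

For class $i$, let $U$ be the set of remaining vertices of that class. Form
$\Gamma$ from $U$ and the remaining edges of class $i$, splitting each end $v$ of
a higher class into at most $\lceil\deg(v)/\Delta_i\rceil$ copies of degree at
most $\Delta_i$. An independent subset of $U$ in $\Gamma$ is independent in the
input graph. An edge that does not survive it in $\Gamma$ does not survive it in
the input graph either.

Put $N=4dn/\Delta_{i-1}\le4n$. We have $|U|\le n\le N/2$ if $i=1$, and
$|U|\le2m/\Delta_{i-1}\le N/2$ otherwise. There are at most
$4m/\Delta_i\le N/2$ copies. So we can pad $\Gamma$ to exactly $N$ vertices. If
$N\le\sqrt n$, one node collects $\Gamma$ and takes an MIS of the subgraph
induced by $U$, which no edge of $\Gamma$ survives. Otherwise we apply the
Proposition with
\[
\Delta=\min(\Delta_i,N),\qquad q=R_i^4,\qquad
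K=\text{the largest power of two with }K^{32}\le g .
\]
We check~\eqref{eq:params}. Since $R_i\ge R_1\ge\lg n$ and $q^{32}\le g$, we have
$\lg n\le q\le K$. Next, $q^{10}=R_i^{40}\le\min(\Delta_i,\sqrt n)\le\Delta$.
Finally, $4R_i\le K$ gives
\[
N\Delta\le4dnR_i=4R_in^2/g\le n^2/K^{31}.
\]
Thus at most $N\Delta/\sqrt q\le4dn/R_i\le8m/R_1$ edges of class $i$ survive.

\paragraph{Analysis.}
The output is an MIS, because each independent set is chosen in the graph that
survived the earlier ones and the last is maximal there. All local computations
take polynomial time once the table is known. It remains to count rounds.

Consider a stage that is not a Luby step. Since $R_i\ge2$, its maximality gives
$R_i\ge\min(\Delta_{i-1},g)^{1/256}$. There are two cases.
\begin{itemize}
\item If $d\ge g$, then every $R_i$ is at least $g^{1/256}$. As $n/\Delta_0=g$,
there are at most $256$ classes. Each takes $\bigO(\lg\lg n)$ rounds.
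\item If $d<g$, then $g>\sqrt n$, so $R_i\ge\Delta_{i-1}^{1/512}$ and there are
$\bigO(\lg\lg n)$ classes. Also $K=n^{\Omega(1)}$, so each class takes
$\bigO(\tau)=\bigO(1)$ rounds.
\end{itemize}
In both cases the stage takes $\bigO(\lg\lg n)$ rounds. It leaves at most
$\bigO(\lg\lg n)\cdot m/R_1\le m/\sqrt{R_1}$ edges, since $R_1\ge\lg n$.

Unless at most $n$ edges are left, such a stage therefore decreases $\lg d$, and
increases $\lg g$, by at least
\[
\tfrac12\lg R_1-1\;\ge\;\tfrac14\lg R_1\;\ge\;\tfrac1{1024}\min(\lg d,\lg g).
\]
So $\lg g$ grows geometrically while $d\ge g$, and afterwards $\lg d$ shrinks
geometrically. Both lie between $1$ and $\lg n$, so there are $\bigO(\lg\lg n)$
such stages. A Luby step is used only when $\min(d,g)<(2\lg n)^{128}$, that is,
when $m$ is within a polylogarithmic factor of $n$ or of $n^2$. It removes a
constant fraction of the edges, so there are $\bigO(\lg\lg n)$ Luby steps. The
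total is $\bigO((\lg\lg n)^2)$ rounds, which proves the Main Theorem.\qed

\section{Conclusion}
\label{s:conclusion}

We have shown that an MIS can be found deterministically in
$\bigO((\lg\lg n)^2)$ rounds of the Congested Clique. Batching reduces the graph
to a skeleton, the skeleton makes small pools of vertices cheap to evaluate, and
the Selector Lemma bounds the number of pools that have to be evaluated.

Each node holds only $\bigO(n)$ words that depend on the input. The algorithm
therefore also runs in the MPC model on $n$ machines with linear memory,
provided the table is supplied and not counted as memory. We do not obtain
linear total memory. We also do not know how to construct the table in
deterministic polynomial time, although a single random table is, with
overwhelming probability, valid for all $n$-vertex graphs at once. It remains
open whether the randomized bound of $\bigO(\lg\lg n)$ rounds can be matched.

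\end{document}
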